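\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\NS}{{\rm NS}}

\begin{document}

\title[Hodge classes on products of $K3$ surfaces]{The K\"ahler Hodge conjecture fails for products of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational cohomology class on a compact K\"ahler manifold is analytic if it is a polynomial in Chern classes of coherent sheaves. Deformations of hyperholomorphic sheaves show that many Hodge classes on products of hyperk\"ahler manifolds are analytic, whether or not the factors are projective. We prove that not all of them are. There is a product of three $K3$ surfaces with a Hodge class of degree six which is not analytic, and such products are dense in moduli. In an explicit one-parameter family the class is algebraic on a dense set of projective fibers and is not analytic on any other fiber.

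This is an application of a general criterion. Two $K3$ surfaces of algebraic dimension one are related by a coherent sheaf acting non-trivially on the holomorphic two-form, possibly with projective parameters, if and only if their transcendental Hodge structures are identified by a surface dominating both Jacobians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec-introduction}

A {\em Hodge class} on a compact K\"ahler manifold $X$ is a rational cohomology class of type $(k,k)$. Cohomology groups, as well as the N\'eron--Severi group $\NS(X)$, have rational coefficients unless other coefficients are indicated.

\begin{defi}
A class in $H^*(X)$ is {\em analytic} if it belongs to the $\QQ$-algebra generated by the Chern classes of coherent sheaves on $X$. The {\em K\"ahler Hodge conjecture} for $X$ is the statement that every Hodge class on $X$ is analytic.
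\end{defi}

Classes of subvarieties are analytic, and so are the Chern classes of reflexive sheaves of Azumaya algebras. For projective $X$ the statement is the usual Hodge conjecture. Zucker showed that subvarieties do not suffice in the K\"ahler case \cite{Zu}. Voisin showed that coherent sheaves do not suffice either, on a general four-dimensional complex torus of Weil type \cite{Vo1}. To our knowledge, the counterexamples known so far are tori and manifolds constructed from tori.

For simply connected hyperk\"ahler manifolds the known results are positive. A stable hyperholomorphic sheaf deforms along twistor lines, and most points of a twistor line are not projective. Markman used this to construct a reflexive Azumaya algebra over $X\times X$ for every manifold $X$ of $K3^{[n]}$-type \cite{Ma1}. Markman and Mehrotra proved a global Torelli theorem for such pairs \cite{MM}; the rigidity conjecture on which it depends is treated in \cite{MMV}. The same method gives the following theorem, which has an analogue for manifolds of $K3^{[n]}$-type \cite{Ma3}.

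\begin{thm}[Buskin \cite{Bu}]
\label{thm-buskin}
Let $S$ and $S'$ be $K3$ surfaces, not necessarily projective. The class in $H^4(S\times S')$ of every Hodge isometry $H^2(S)\to H^2(S')$ is analytic.
\end{thm}

None of these arguments distinguishes projective manifolds from K\"ahler ones. The following question therefore asks how far they can be expected to reach.

\begin{question}
\label{question}
Does the K\"ahler Hodge conjecture hold for simply connected compact hyperk\"ahler manifolds, or at least for products of $K3$ surfaces?
\end{question}

We show that the answer is negative. Voisin's argument does not apply here, since it relies on every stable sheaf being projectively flat.

Let $S$ be a $K3$ surface with holomorphic symplectic form $\sigma_S$. Let $T(S)$ be the smallest rational subspace of $H^2(S)$ whose complexification contains $\sigma_S$. It is a sub-Hodge structure. The surface $S$ has algebraic dimension one if and only if the intersection pairing on $T(S)$ is degenerate \cite[Ch. 17]{Hu}. In that case $S$ has an elliptic fibration, and the class $f$ of a fiber spans the radical of $T(S)$. The {\em Jacobian} $J$ of the fibration is a projective elliptic $K3$ surface with a section, and
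\[
T(S)/\QQ f\ \cong\ T(J).
\]
If $S'$ is a second such surface, with Jacobian $J'$, then an isomorphism of Hodge structures $\varphi:T(S)\to T(S')$ induces an isomorphism $\bar{\varphi}:T(J)\to T(J')$. We call $\varphi$ a {\em similarity} if it multiplies the intersection pairing by a rational number.

A class $\gamma\in H^*(S\times Y)$ defines a homomorphism $\gamma_*:H^2(S,\CC)\to H^*(Y,\CC)$, given by $\gamma_*(x)=\int_Sx\cup\gamma$. The two main results are as follows.

\begin{thm}
\label{thm-criterion}
Let $S$ and $S'$ be $K3$ surfaces of algebraic dimension one, with Jacobians $J$ and $J'$. The following conditions are equivalent.
\begin{enumerate}
\item
\label{item-two}
There is an analytic class $\gamma$ on $S\times S'$ with $\gamma_*(\sigma_S)\neq 0$.
\item
\label{item-three}
There are a projective manifold $Y$ and an analytic class $\gamma$ on $S\times S'\times Y$ with $\gamma_*(\sigma_S)\neq 0$.
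\item
\label{item-cover}
There are an isomorphism of Hodge structures $\varphi:T(S)\to T(S')$, a connected smooth projective surface $W$, and surjective morphisms $g:W\to J$ and $g':W\to J'$, such that $g^*=g'^*\circ\bar{\varphi}$ on $T(J)$.
\end{enumerate}
If they hold, then every isomorphism of Hodge structures $T(S)\to T(S')$ is a similarity.
\end{thm}

\begin{thm}
\label{thm-counterexample}
\begin{enumerate}
\item
\label{item-fails}
Let $S$ and $S'$ be $K3$ surfaces of algebraic dimension one admitting an isomorphism of Hodge structures $T(S)\to T(S')$ which is not a similarity. Let $S''$ be a projective $K3$ surface such that the Hodge structures $T(S'')$ and $T(S)/\QQ f$ are isomorphic. Then $S\times S'\times S''$ has a Hodge class of degree six which is not analytic.
\item
\label{item-dense}
Such triples $(S,S',S'')$ exist. Their periods are dense in $\Omega^3$, where $\Omega$ is the period domain of marked $K3$ surfaces.
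\end{enumerate}
\end{thm}

Theorem \ref{thm-criterion} is proven in Section \ref{sec-criterion}. The idea is to take fiberwise Fourier--Mukai transforms along $S$ and $S'$. They turn a sheaf on $S\times S'\times Y$ into sheaves on the projective manifold $J\times J'\times Y$, twisted by a Brauer class of infinite order. That class has finite order on the support of a twisted sheaf, and this forces the two symplectic forms to be proportional there. The transform itself is well known. It is the spectral cover construction of \cite{FMW}, in the twisted form found in \cite{Ca,DP}, and it was applied to non-algebraic elliptic surfaces in \cite{BM}. We give a direct account of the little that we need.

Our main example is explicit. Let $J$ be the elliptic $K3$ surface
\begin{equation}
\label{eq-weierstrass}
y^2=x^3+x+z^{11}.
\end{equation}
Set $\zeta:=\exp(2\pi i/11)$ and $\epsilon:=1+\zeta$. Let $u$ be the isometry of $T(J)$ induced by the automorphism $z\mapsto\zeta z$. Let $J_t$, $t\in\CC$, be the family of Tate--Shafarevich twists of $J$, recalled in Section \ref{sec-regluing}. The cohomology of $J_t$ is identified with that of $J$. Choose a basis $\{x_i\}$ of $T(J)$, let $\{x^i\}$ be the dual basis, and set
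\begin{equation}
\label{eq-xi}
\xi\ :=\ \sum_i\Bigl(x_i\otimes f-f\otimes(x_i+ux_i)\Bigr)\otimes x^i\ \in\ H^6(J\times J\times J).
\end{equation}

\begin{thm}
\label{thm-family}
Set $X_t:=J_{\epsilon t}\times J_t\times J$. The class $\xi$ is a Hodge class on $X_t$ for every $t\in\CC$. There is a countable dense subgroup $P\subset\CC$ with the following properties.
\begin{enumerate}
\item
\label{item-algebraic}
If $t\in P$, then $X_t$ is projective and $\xi$ is algebraic.
\item
\label{item-not-analytic}
If $t\notin P$, then $\xi$ is not analytic on $X_t$.
\end{enumerate}
Moreover, if $F$ is a coherent sheaf on $X_0=J^3$ and $\ch(F)_*$ does not annihilate the symplectic form of the first factor, then $F$ does not extend to a flat family of sheaves on the $X_t$ over any disc around $0$.
\end{thm}

So the variational form of the K\"ahler Hodge conjecture fails as well for products of $K3$ surfaces. Theorems \ref{thm-counterexample} and \ref{thm-family} are proven in Section \ref{sec-example}.

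Theorem \ref{thm-criterion} also has a consequence for projective surfaces. Combined with Theorem \ref{thm-buskin}, it represents an isometry by a single $K$-correspondence in the sense of \cite{Vo2}.

\begin{cor}
\label{cor-cover}
Let $J$ and $J'$ be elliptic $K3$ surfaces with sections and let $\psi:T(J)\to T(J')$ be a rational Hodge isometry. There are a connected smooth projective surface $W$ and surjective morphisms $g:W\to J$ and $g':W\to J'$, such that $g^*$ is a rational multiple of $g'^*\circ\psi$ on $T(J)$.
\end{cor}

These results do not contradict the Hodge conjecture for projective varieties. They also leave Question \ref{question} open for irreducible holomorphic symplectic manifolds and for products of two $K3$ surfaces. For two surfaces of algebraic dimension one, Theorem \ref{thm-criterion} reduces the question to the existence of the surface $W$.

\subsection{Chern characters and twisted sheaves}
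\label{sec-conventions}

A bounded complex with coherent cohomology on a complex manifold $M$ has a class in the topological $K$-theory of each relatively compact open subset \cite{AH}. Hence it has a Chern character in $H^*(M)$, also when $M$ is not compact. The Chern character is additive in exact triangles. It is compatible with restriction to open subsets and with tensor products by line bundles. For a sheaf, its leading term is the class of the support, counted with multiplicities. If $M$ is compact and K\"ahler, its components are Hodge classes \cite{Vo1,Gri}.

We use $\theta$-twisted coherent sheaves, for $\theta\in H^2(M,\ko^*)$, in the sense of \cite{Ca}. We do {\em not} assume that $\theta$ has finite order, and we write $H^2(M,\ko^*)$ additively. Suppose that $M=M_0\cup M_1$ is an open covering and that $L$ is a line bundle on $M_0\cap M_1$. A pair of sheaves $G_i$ on $M_i$, with an isomorphism $G_0\cong G_1\otimes L$ on the overlap, is a twisted sheaf. Its class is, up to a sign convention, the image of $L$ under the Mayer--Vietoris homomorphism $H^1(M_0\cap M_1,\ko^*)\to H^2(M,\ko^*)$.

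\begin{lem}
\label{lem-torsion}
Let $G$ be a $\theta$-twisted coherent sheaf on $M$. Let $k:W\to M$ be a holomorphic map from a connected complex manifold, whose image is contained in the support of $G$. Then $k^*\theta$ has finite order.
\end{lem}

\begin{proof}
Every fiber of $k^*G$ is non-zero, so its rank $r$ is positive. Its determinant is a line bundle twisted by $r\cdot k^*\theta$. Hence $r\cdot k^*\theta=0$.
\end{proof}

\section{$K3$ surfaces of algebraic dimension one}

The material in this section is standard. The family below is a Tate--Shafarevich line \cite{Ma2}, also called a degenerate twistor line \cite{Ve}.

\subsection{Regluing an elliptic fibration}
\label{sec-regluing}

Let $\pi:J\to\PP^1$ be an elliptic $K3$ surface with a section $s$, fiber class $f$, and symplectic form $\sigma$. Choose a coordinate $z$ on $\PP^1$ and a small disc $U_0$ around $z=0$, such that $\pi$ is smooth over $U_0$. Set $U_1:=\PP^1\setminus\{0\}$ and $U_{01}:=U_0\cap U_1$. Denote their inverse images in $J$ by $J^0$, $J^1$ and $J^{01}$.

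Write $J^0$ as the quotient of $U_0\times\CC$ by a family of lattices, with the coordinate $w$ on $\CC$ chosen so that $s=\{w=0\}$ and $\sigma=dw\wedge dz$. Given a smooth function $a$ on an open subset of $U_0$, let $\tau_a$ be the translation $(z,w)\mapsto(z,w+a(z))$. Then
\begin{equation}
\label{eq-translation}
\tau_a^*\sigma=\sigma+\pi^*d(a\,dz).
\end{equation}

For $t\in\CC$ set $a_t(z):=-t/(2\pi iz)$ and $\tau:=\tau_{a_t}$. Let $J_t$ be the compact complex surface obtained from $J^0$ and $J^1$ by identifying $x\in J^{01}\subset J^0$ with $\tau(x)\in J^1$. The surfaces $J_t$ form a smooth proper family over $\CC$. The form $\sigma$ on the two charts defines a symplectic form $\sigma_t$ on $J_t$.

\begin{lem}
\label{lem-period}
There is a diffeomorphism $J\to J_t$ over $\PP^1$, depending continuously on $t$, which pulls the class of $\sigma_t$ back to $\sigma+tf$. Its restriction to $J^1$ is homotopic to the inclusion of the chart $J^1$. In particular, $J_t$ is a $K3$ surface.
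\end{lem}

\begin{proof}
Let $\chi$ be a smooth function on $U_0$ which is equal to $0$ near the center and to $1$ near the boundary. Define the diffeomorphism to be $\tau_{-\chi a_t}$ in the chart $J^0$, and to be the identity of the chart $J^1$ away from $U_0$. In the chart $J^1$ it is translation by $(1-\chi)a_t$, which is homotopic to the identity. By (\ref{eq-translation}), it pulls $\sigma_t$ back to $\sigma-\pi^*d(\chi a_t\,dz)$. Stokes' theorem gives $-\int_{U_0}d(\chi a_t\,dz)=t$.
\end{proof}

We identify $H^*(J_t)$ with $H^*(J)$ by this diffeomorphism. By Kodaira's theory, every $K3$ surface with an elliptic fibration is isomorphic to some $J_t$, where $J$ is its Jacobian. Indeed, the analytic Tate--Shafarevich group of $J$ is a quotient of $H^1(\PP^1,\Omega^1)$, and the latter is spanned by the cocycle $dz/z$. See \cite{Ko} and \cite[Ch. 11, Sec. 5]{Hu}.

\subsection{The transcendental Hodge structure}

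Set $T:=T(J)$. The surface $J$ is projective. So $T$ is an irreducible Hodge structure and the pairing on it is non-degenerate. Set
\[
P\ :=\ \{(x,\sigma)\ :\ x\in T\}\ =\ \{(x,\sigma)\ :\ x\in H^2(J)\}.
\]
This is a countable $\QQ$-subspace of $\CC$. It spans $\CC$ over $\RR$ and is thus dense.

For every $t$, the subspace $T\oplus\QQ f$ is a sub-Hodge structure of $H^2(J_t)$. Its $(2,0)$-part is spanned by $\sigma+tf$ and its $(1,1)$-part is $T^{1,1}\oplus\CC f$. Its quotient by $\QQ f$ is the Hodge structure $T$, so its Hodge classes are the multiples of $f$.

\begin{lem}
\label{lem-T}
\begin{enumerate}
\item
\label{item-t-in-P}
If $t\in P$, then $J_t$ is projective and the projection $T(J_t)\to T$ is a Hodge isometry.
\item
\label{item-t-not-in-P}
If $t\notin P$, then $T(J_t)=T\oplus\QQ f$ and $J_t$ has algebraic dimension one. Every endomorphism of the Hodge structure $T(J_t)$ is a rational scalar.
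\end{enumerate}
\end{lem}

\begin{proof}
The subspace $T(J_t)$ of $T\oplus\QQ f$ surjects onto $T$. It is therefore either the whole space or a graph $\{x+(y,x)f:x\in T\}$, with $y\in T$. The complexification of this graph contains $\sigma+tf$ exactly when $t=(y,\sigma)$. In that case $T(J_t)$ is isometric to $T$, its orthogonal complement contains a class of positive square, and $J_t$ is projective. Otherwise $T(J_t)=T\oplus\QQ f$, which is degenerate.

Let $t\notin P$ and let $h$ be an endomorphism of $T(J_t)$. It preserves $\QQ f$. After subtracting a scalar we may assume that $h(f)=0$, so that $h$ factors through $T$. If $h\neq 0$, its image is a proper sub-Hodge structure of $T(J_t)$ isomorphic to $T$. This contradicts the minimality of $T(J_t)$.
\end{proof}

Let $J'$ be a second elliptic $K3$ surface with a section. We mark the objects attached to it by a prime.

\begin{lem}
\label{lem-periods}
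Let $h:T\to T'$ be a non-zero morphism of Hodge structures, and write $h(\sigma)=\nu\sigma'$. Then $\nu P'=P$.
\end{lem}

\begin{proof}
The morphism $h$ is bijective, hence so is its adjoint $h^\dagger:T'\to T$. For $x\in T'$ we have $\nu\,(x,\sigma')=(h^\dagger x,\sigma)$.
\end{proof}

\section{The spectral sheaves of a coherent sheaf}

Throughout this section $S:=J_t$ and $Y$ is a complex manifold.

\subsection{The twisted Poincar\'e sheaf}

Let $r$ and $q$ be the first and second projections from $J\times_{\PP^1}J$ to $J$. Let $I_\Delta$ be the ideal sheaf of the diagonal and set $\kp:=I_\Delta\otimes r^*\ko(s)$. The sheaf $\kp$ is flat with respect to both projections. If $x$ is a point of a smooth fiber $E$ of $\pi$, then $\kp$ restricts to $q^{-1}(x)=E$ as the line bundle $\ko_E(s-x)$ of degree zero.

\begin{lem}
\label{lem-gerbe}
There is a line bundle $L$ on $J^{01}$ such that
\[
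(\tau\times 1)_*\kp\ \cong\ \kp\otimes q^*L
\]
over $U_{01}$. Let $\alpha\in H^2(J,\ko^*)$ be the class determined by $L$ and the covering $J=J^0\cup J^1$. Then $\alpha=\exp(2\pi i\eta)$ for a class $\eta\in H^2(J,\ko)$ satisfying
\begin{equation}
\label{eq-eta}
(\eta,\sigma)=\pm t.
\end{equation}
\end{lem}

\begin{proof}
Line bundles of degree zero on an elliptic curve are invariant under translation. The line bundles $(\tau\times1)_*\kp$ and $\kp$ thus agree on each fiber of $q$, and so they differ by a pullback $q^*L$. Restricting to $r^{-1}(s)$ we find that $L\cong\ko(s-\tau^{-1}(s))$, since all line bundles on $U_{01}$ are trivial. Hence $L$ has degree zero on the fiber $E_z$ over $z$, and its Abel--Jacobi image in the coordinate $w$ is $a_t(z)$.

The punctured disc $U_{01}$ is Stein, so $H^1(J^{01},\ko)=H^0(U_{01},R^1\pi_*\ko)$. By Abel's theorem and Serre duality, there is a class $m$ in this space such that $\int_{E_z}m\wedge dw=\pm a_t(z)$ and such that $\exp(2\pi im)$ agrees with $L$ on every fiber. It follows that $L\cong\exp(2\pi im)$. Up to sign, we may take $\eta$ to be the image of $m$ under the Mayer--Vietoris homomorphism. Stokes' theorem yields
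\[
(\eta,\sigma)=\pm\oint\Bigl(\int_{E_z}m\wedge dw\Bigr)dz=\pm\oint a_t(z)\,dz=\pm t.
\]
\end{proof}

The sign in (\ref{eq-eta}) plays no role below.

We keep the letters $\pi$, $r$, $q$, $\tau$, $\kp$ after taking the product with $Y$ and restricting to an open subset $U\subset\PP^1$. For coherent sheaves $F$ and $G$ on $\pi^{-1}(U)\times Y$ set
\[
\Phi(F):=Rq_*(r^*F\otimes\kp),\qquad \Psi(G):=Rr_*(q^*G\otimes\kp).
\]
These are bounded complexes with coherent cohomology. The sequence defining $I_\Delta$ and flat base change give exact triangles
\begin{align}
\label{eq-triangle-Phi}
&\Phi(F)\longrightarrow\pi^*R\pi_*\bigl(F(s)\bigr)\longrightarrow F(s),\\
\label{eq-triangle-Psi}
&\Psi(G)\longrightarrow\bigl(\pi^*R\pi_*G\bigr)(s)\longrightarrow G(s).
\end{align}
Over $U_{01}$, Lemma \ref{lem-gerbe} and the projection formula give isomorphisms
\begin{equation}
\label{eq-intertwining}
\Phi(\tau^*F)\cong\Phi(F)\otimes L,\qquad \Psi(G\otimes L)\cong\tau_*\Psi(G),
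\end{equation}
which are functorial in $F$ and $G$.

A coherent sheaf $F$ on $S\times Y$ is a pair of sheaves $F_i$ on $J^i\times Y$ with an isomorphism $F_0\cong\tau^*F_1$. By (\ref{eq-intertwining}), the $k$-th cohomology sheaves of $\Phi(F_0)$ and $\Phi(F_1)$ form an $\alpha$-twisted coherent sheaf on $J\times Y$.

\begin{defi}
We denote this twisted sheaf by $\Phi^k(F)$ and call it the $k$-th {\em spectral sheaf} of $F$.
\end{defi}

In the same way, a $(-\alpha)$-twisted sheaf $G$ on $J\times Y$ yields untwisted coherent sheaves $\Psi^k(G)$ on $S\times Y$. Both constructions are $\ko_Y$-linear and local over $Y$. They therefore apply to sheaves carrying an additional twist by a class $\beta\in H^2(Y,\ko^*)$, and they preserve that twist. For example, if $F$ is $\beta$-twisted, then $\Phi^k(F)$ is $(\alpha+\beta)$-twisted.

\subsection{The support of the spectral sheaves}

\begin{lem}
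\label{lem-nonvanishing}
Let $F$ be a $\beta$-twisted coherent sheaf on $S\times Y$. Let $b\in\PP^1$ be a regular value of $\pi$, and assume that the support of $F$ has a point over $(b,y)\in\PP^1\times Y$. Then the support of some $\Phi^k(F)$ has a point over $(b,y)$.
\end{lem}

\begin{proof}
Let $K$ be the derived restriction of $F$ to the elliptic curve $E$ over $(b,y)$. Then $K\neq0$. By base change, the derived restriction of $\Phi(F)$ to $E$ is the Fourier--Mukai transform of $K$ with respect to a Poincar\'e line bundle. This transform is an equivalence \cite{Mu}, so the restriction does not vanish.
\end{proof}

\begin{prop}
\label{prop-dominant}
Assume that $Y$ is compact and K\"ahler. Let $F$ be an untwisted coherent sheaf on $S\times Y$ with $\ch(F)_*(\sigma_S)\neq0$. Then the support of some $\Phi^k(F)$ surjects onto $J$.
\end{prop}

\begin{proof}
Assume the contrary. The images in $J$ of the supports are closed analytic subsets, so they are contained in a curve $C\subset J$. We may assume that $C$ contains the fiber over $z=0$. Set $V:=J\setminus C$, an open subset of $J^1$.

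The complex $\Phi(F_1)$ is acyclic on $V\times Y$. The base $U_1$ is contractible, so the Chern character of $R\pi_*(F_1(s))$ is the pullback of a class $\delta\in H^*(Y)$. The triangle (\ref{eq-triangle-Phi}) and the homotopy in Lemma \ref{lem-period} show that the class
\[
\ch(F)-e^{-s}\otimes\delta\ \in\ H^*(J)\otimes H^*(Y)
\]
restricts to zero on $V\times Y$. The kernel of $H^2(J)\to H^2(V)$ is spanned by the components of $C$. Consequently, the K\"unneth component of $\ch(F)$ in $H^2(J)\otimes H^*(Y)$ belongs to $\NS(J)\otimes H^*(Y)$. Thus $\ch(F)_*(\sigma)=0$, and for every $k$ we get
\[
\ch_k(F)_*(\sigma_t)=t\cdot\ch_k(F)_*(f).
\]
Now $\ch_k(F)$ is a Hodge class on $S\times Y$. The left hand side has type $(k,k-2)$, while the right hand side has type $(k-1,k-1)$. Both vanish, contrary to the hypothesis.
\end{proof}

\section{A criterion for analytic correspondences}
\label{sec-criterion}

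We prove Theorem \ref{thm-criterion} in this section. Write $S=J_t$ and $S'=J'_{t'}$. Then $t\notin P$ and $t'\notin P'$, by Lemma \ref{lem-T}. Let $\alpha,\eta$ and $\alpha',\eta'$ be the classes of Lemma \ref{lem-gerbe}. Condition (\ref{item-two}) is the special case of Condition (\ref{item-three}) in which $Y$ is a point.

\subsection{From a sheaf to a surface}

\begin{lem}
\label{lem-surface}
Assume Condition (\ref{item-three}) of Theorem \ref{thm-criterion}. There are a connected smooth projective surface $W$, a surjective morphism $g:W\to J$, and a morphism $g':W\to J'$, such that $g^*\alpha+g'^*\alpha'$ has finite order.
\end{lem}

\begin{proof}
The rational classes $\gamma$ with $\gamma_*(\sigma_S)=0$ form the graded subalgebra
\[
\bigl(H^0(S)\oplus\NS(S)\oplus H^4(S)\bigr)\otimes H^*(S'\times Y).
\]
Hence there is a coherent sheaf $F$ on $S\times S'\times Y$ with $\ch(F)_*(\sigma_S)\neq0$. Proposition \ref{prop-dominant} provides an $\alpha$-twisted coherent sheaf $G$ on $J\times S'\times Y$, and an irreducible component $Z$ of its support which surjects onto $J$.

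Suppose first that the image of $Z$ in $S'$ lies in a fiber of the elliptic fibration. Then $Z$ is projective. Cutting by general hyperplanes and resolving singularities, we obtain a connected smooth projective surface $W$ which maps to $Z$ and surjects onto $J$. The pullback of $\alpha$ to $W$ has finite order, by Lemma \ref{lem-torsion}. We let $g'$ be a constant map.

Otherwise, a dense open subset of $Z$ lies over regular values of the fibration of $S'$. Consider $G$ as a sheaf on $S'\times(J\times Y)$, twisted by a class from the second factor. Its spectral sheaves with respect to $S'$ are $(\alpha+\alpha')$-twisted sheaves on the projective manifold $J'\times J\times Y$. By Lemma \ref{lem-nonvanishing}, the union of their supports has dense image in $J$. So an irreducible component of one of these supports surjects onto $J$. We obtain $W$ from this component as before, and apply Lemma \ref{lem-torsion}.
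\end{proof}

\begin{prop}
\label{prop-similarity}
Let $(W,g,g')$ be as in Lemma \ref{lem-surface}. Then $g'$ is surjective. There is a similarity $\varphi:T(S)\to T(S')$, which is an isomorphism of Hodge structures and satisfies $g^*=g'^*\circ\bar{\varphi}$ on $T$.
\end{prop}

\begin{proof}
\underline{Step 1:} We derive two relations between $t$ and $t'$. Let $d>0$ and $d'\geq0$ be the degrees of $g$ and $g'$. The morphisms of Hodge structures
\[
e:=g'_*g^*:T\to T',\qquad e^\dagger:=g_*g'^*:T'\to T
\]
are adjoint. Write $e(\sigma)=\mu\sigma'$ and $e^\dagger(\sigma')=\mu'\sigma$. Set $\tilde{t}:=(\eta,\sigma)$ and $\tilde{t}':=(\eta',\sigma')$. Then $\tilde{t}=\pm t$ and $\tilde{t}'=\pm t'$, by (\ref{eq-eta}).

By the exponential sequence, $g^*\eta+g'^*\eta'$ is the $(0,2)$-part of a rational class $c\in H^2(W)$. Pairing $c$ with $g^*\sigma$ and with $g'^*\sigma'$ we get
\begin{align}
\label{eq-first}
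d\,\tilde{t}+\mu\,\tilde{t}'&=(g_*c,\sigma)\ \in\ P,\\
\label{eq-second}
\mu'\,\tilde{t}+d'\,\tilde{t}'&=(g'_*c,\sigma')\ \in\ P'.
\end{align}

\underline{Step 2:} We show that $e$ is a similarity. Equation (\ref{eq-first}) implies that $\mu\neq0$, since $t\notin P$. So $e$ is an isomorphism and $\mu P'=P$, by Lemma \ref{lem-periods}. Multiply (\ref{eq-second}) by $\mu$ and subtract $d'$ times (\ref{eq-first}). The result is
\[
(\mu\mu'-dd')\,\tilde{t}\ \in\ P.
\]
The number $\nu:=\mu\mu'-dd'$ is the eigenvalue on $\sigma$ of the endomorphism $e^\dagger e-dd'$ of $T$. If this endomorphism were non-zero, then Lemma \ref{lem-periods} would give $\nu P=P$, and $t$ would belong to $P$. We conclude that
\begin{equation}
\label{eq-similarity}
e^\dagger e=dd'.
\end{equation}
In particular $d'>0$, and $g'$ is surjective.

\underline{Step 3:} We compare the two pullbacks. Set $\lambda:=g^*-\frac{1}{d'}g'^*e:T\to H^2(W)$. Equation (\ref{eq-similarity}) yields
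\[
\bigl(\lambda(\sigma),\lambda(\bar{\sigma})\bigr)=d\,(\sigma,\bar{\sigma})-\frac{1}{d'}(e\sigma,e\bar{\sigma})=0.
\]
The holomorphic two-form $\lambda(\sigma)$ thus vanishes. Hence $\lambda=0$, as $T$ is irreducible.

\underline{Step 4:} It remains to lift $e$ to $T(S)=T\oplus\QQ f$. By (\ref{eq-first}), there are $y\in T$ and $n\in\{d,-d\}$ such that $\mu t'=nt+(y,\sigma)$. Define $\varphi_0:T\oplus\QQ f\to T'\oplus\QQ f'$ by
\[
\varphi_0(x):=e(x)+(y,x)f'\quad (x\in T),\qquad \varphi_0(f):=nf'.
\]
This map is bijective. It sends $\sigma+tf$ to $\mu(\sigma'+t'f')$, and $T^{1,1}\oplus\CC f$ to $(T')^{1,1}\oplus\CC f'$. So it is an isomorphism of Hodge structures. It multiplies the pairing by $dd'$. The isomorphism $\varphi:=\varphi_0/d'$ has the required properties, by Step 3.
\end{proof}

We have shown that Condition (\ref{item-three}) implies Condition (\ref{item-cover}). It also implies the last assertion of Theorem \ref{thm-criterion}, because any two isomorphisms of Hodge structures $T(S)\to T(S')$ differ by a rational scalar, by Lemma \ref{lem-T}(\ref{item-t-not-in-P}).

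\subsection{From a surface to a sheaf}

We now assume Condition (\ref{item-cover}) and prove Condition (\ref{item-two}). This implication is not used in Section \ref{sec-example}.

\medskip
\noindent
\underline{Step 1:} We arrange that $g^*\alpha+g'^*\alpha'$ has finite order. Write $\bar{\varphi}(\sigma)=\nu\sigma'$ and $\varphi(f)=nf'$, with $n\in\QQ^*$. The equality $\varphi(\sigma+tf)=\nu(\sigma'+t'f')$ shows that $\nu t'-nt\in P$. We have $g^*\sigma=\nu g'^*\sigma'$. So $g^*\eta$ and $g'^*\eta'$ both lie on the line $\CC g^*\bar{\sigma}$, and
\[
(g^*\eta,g^*\sigma)=\pm\deg(g)\,t,\qquad (g'^*\eta',g^*\sigma)\equiv\pm\deg(g')\,nt\pmod{P}.
\]
A class on this line whose pairing with $g^*\sigma$ lies in $P$ is the $(0,2)$-part of a class in $g^*T$. Hence there are non-zero integers $m$ and $m'$, such that $mg^*\eta+m'g'^*\eta'$ is the $(0,2)$-part of a rational class.

Fiberwise multiplication by $m$ is a dominant rational self-map of $J$, which multiplies $\sigma$ by $m$. Compose $g$ with it, compose $g'$ with multiplication by $m'$, and blow up $W$ to resolve the indeterminacies. For the new morphisms, $g^*\alpha+g'^*\alpha'$ has finite order. The forms $g^*\sigma$ and $g'^*\sigma'$ remain non-zero and proportional, so $g'_*g^*:T\to T'$ is non-zero.

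\medskip
\noindent
\underline{Step 2:} We construct the sheaves. On a smooth projective surface, every torsion class in $H^2(W,\ko^*)$ is the class of a non-zero twisted vector bundle \cite{Gro}. Choose such a bundle for $-(g^*\alpha+g'^*\alpha')$ and let $G$ be its direct image under $(g,g'):W\to J\times J'$. Applying the functors $\Psi^k$ in the first variable, and then the functors $\Psi^l$ in the second, we obtain finitely many untwisted coherent sheaves $F^{k,l}$ on $S\times S'$. Set
\[
\gamma:=\sum_{k,l}(-1)^{k+l}\ch(F^{k,l}).
\]

\medskip
\noindent
\underline{Step 3:} We compute $\gamma$ on the chart $J^1\times(J')^1$, where all the sheaves involved are untwisted. For a class $\theta$ on this chart, denote by $[\theta]$ its K\"unneth component in
\[
\bigl(H^2(J^1)/\NS(J)\bigr)\otimes\bigl(H^2((J')^1)/\NS(J')\bigr),
\]
where we divide by the images of the N\'eron--Severi groups. The space $T\otimes T'$ injects into this tensor product.

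The Chern character of the middle term of (\ref{eq-triangle-Psi}) is the product of $e^s$ with a class from the other factor, so it does not contribute to $[\,\cdot\,]$. Multiplication by $e^s$ does not change $[\,\cdot\,]$. Each of the two transforms therefore multiplies $[\ch]$ by $-1$, and $[\gamma]=[\ch(G)]$. On the chart, $\ch_2(G)$ is a positive multiple of the restriction of $(g,g')_*[W]$. The component of the latter class in $T\otimes T'$ is $g'_*g^*\neq0$. Hence $\gamma_*$ does not vanish on $T\subset T(S)$. Its kernel is a rational subspace, and so $\gamma_*(\sigma_S)\neq0$. This completes the proof of Theorem \ref{thm-criterion}. \hfill$\Box$

\medskip
\noindent
{\bf Proof of Corollary \ref{cor-cover}.}
Set $\sigma':=\psi(\sigma)$, so that $P'=P$, and choose $t\notin P$. Extend $\psi$ by sending $f$ to $f'$ and $s$ to $s'$. By Witt's theorem it extends further to an isometry $H^2(J)\to H^2(J')$. The extension sends $\sigma+tf$ to $\sigma'+tf'$, so it is a Hodge isometry $H^2(J_t)\to H^2(J'_t)$. Its class is analytic, by Theorem \ref{thm-buskin}. Theorem \ref{thm-criterion} now provides $\varphi$, $W$, $g$ and $g'$. Finally, $\bar{\varphi}$ is a rational multiple of $\psi$, by Lemma \ref{lem-T}(\ref{item-t-not-in-P}). \hfill$\Box$

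\section{Proof of Theorems \ref{thm-counterexample} and \ref{thm-family}}
\label{sec-example}

\noindent
{\bf Proof of part (\ref{item-fails}) of Theorem \ref{thm-counterexample}.}
Let $\varphi:T(S)\to T(S')$ be an isomorphism of Hodge structures which is not a similarity. It maps $\QQ f$ onto $\QQ f'$, and we rescale it so that $\varphi(f)=f'$. The classes $f$ and $f'$ have type $(1,1)$. Hence the homomorphism
\begin{equation}
\label{eq-iota}
T(S)\longrightarrow H^4(S\times S'),\qquad x\longmapsto x\otimes f'-f\otimes\varphi(x)
\end{equation}
has bidegree $(1,1)$. It annihilates $f$. We thus get a homomorphism
\[
H^2(S'')\longrightarrow T(S'')\ \cong\ T(S)/\QQ f\longrightarrow H^4(S\times S')
\]
of bidegree $(1,1)$, in which the first arrow is the orthogonal projection. By Poincar\'e duality on $S''$, it corresponds to a Hodge class $\xi\in H^6(S\times S'\times S'')$.

Choose elements $x_i\in T(S)$ which map to a basis of $T(S)/\QQ f$. There is a basis $\{y^i\}$ of $T(S'')$ such that
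\[
\xi=\sum_i\bigl(x_i\otimes f'-f\otimes\varphi(x_i)\bigr)\otimes y^i.
\]
We have $(\sigma_S,f)=0$, and the numbers $(\sigma_S,x_i)$ are not all zero. Therefore
\[
\xi_*(\sigma_S)=f'\otimes\sum_i(\sigma_S,x_i)\,y^i\ \neq\ 0.
\]
If $\xi$ were analytic, then Condition (\ref{item-three}) of Theorem \ref{thm-criterion} would hold with $Y=S''$, and $\varphi$ would be a similarity. \hfill$\Box$

\medskip
\noindent
{\bf Proof of Theorem \ref{thm-family}.}
The discriminant of (\ref{eq-weierstrass}) is a multiple of $4+27z^{22}$, which has simple roots. In the coordinate $v=1/z$ the equation becomes $y^2=x^3+v^8x+v$, which is smooth over $v=0$. So $J$ is an elliptic $K3$ surface with a section, and $\sigma=dx\wedge dz/y$. We have $u(\sigma)=\zeta\sigma$. Set $h:=1+u$. Then $h$ is an automorphism of the Hodge structure $T$, and $h(\sigma)=\epsilon\sigma$. It is not a similarity, since
\[
(h\sigma,h\bar{\sigma})/(\sigma,\bar{\sigma})=|\epsilon|^2=2+2\cos(2\pi/11)
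\]
is irrational. Note that $\epsilon P=P$, by Lemma \ref{lem-periods}.

Let $\varphi$ be the automorphism of $T\oplus\QQ f$ which acts as $h$ on $T$ and fixes $f$. Then
\[
\varphi(\sigma+\epsilon tf)=\epsilon(\sigma+tf).
\]
So, for every $t$, the map $\varphi$ is an isomorphism from the sub-Hodge structure $T\oplus\QQ f$ of $H^2(J_{\epsilon t})$ onto the sub-Hodge structure $T\oplus\QQ f$ of $H^2(J_t)$. Formula (\ref{eq-iota}) applies to it and yields the class (\ref{eq-xi}). Hence $\xi$ is a Hodge class on every $X_t$.

Part (\ref{item-not-analytic}). If $t\notin P$, then $\epsilon t\notin P$. By Lemma \ref{lem-T}, both $J_{\epsilon t}$ and $J_t$ have algebraic dimension one, and $\varphi$ is an isomorphism $T(J_{\epsilon t})\to T(J_t)$ which is not a similarity. The preceding proof shows that $\xi$ is not analytic.

Part (\ref{item-algebraic}). If $t\in P$, then all three factors are projective. Let $\rho_t:T\to T(J_t)$ be the inverse of the Hodge isometry in Lemma \ref{lem-T}(\ref{item-t-in-P}). Set
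\[
\xi':=\sum_i\Bigl(\rho_{\epsilon t}(x_i)\otimes f-f\otimes\rho_t(x_i)-f\otimes\rho_t(ux_i)\Bigr)\otimes x^i.
\]
Each of the three sums is the product of a fiber class with the class of a Hodge isometry between the transcendental parts of the other two factors. Such an isometry extends to the full second cohomology, by Witt's theorem, and the extension changes its class by products of divisors. So $\xi'$ is algebraic, by Theorem \ref{thm-buskin}. The difference $\xi-\xi'$ is a Hodge class in $f\otimes f\otimes T$, and hence it vanishes.

Finally, suppose that a sheaf $F$ as in the last assertion extends to a flat family $F_t$ over a disc. The class $\ch(F_t)$ is constant, so $\ch(F_t)_*$ does not vanish on the subspace $T$ of the cohomology of the first factor. Choose $t\notin P$ in the disc. Then $T\subset T(J_{\epsilon t})$, and so $\ch(F_t)_*(\sigma_{\epsilon t})\neq0$. Theorem \ref{thm-criterion} implies that $\varphi$ is a similarity, a contradiction. \hfill$\Box$

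\medskip
\noindent
{\bf Proof of part (\ref{item-dense}) of Theorem \ref{thm-counterexample}.}
The triple $(J_{\epsilon t},J_t,J)$ satisfies the hypotheses of part (\ref{item-fails}) for every $t\notin P$. These hypotheses depend only on the second cohomology of each of the three surfaces up to rational Hodge isometry. The group of rational isometries of the $K3$ lattice is dense in the group of real isometries, and the latter acts transitively on $\Omega$. Every point of $\Omega$ is the period of a marked $K3$ surface \cite[Ch. 7]{Hu}. Applying rational isometries to the three periods independently, we obtain a dense subset of $\Omega^3$ consisting of periods of triples which satisfy the hypotheses. \hfill$\Box$

\begin{thebibliography}{MMV}

\bibitem[AH]{AH} Atiyah, M. F., Hirzebruch, F.:
{\em Analytic cycles on complex manifolds.\/}
Topology 1 (1962), 25--45.

\bibitem[BM]{BM} Br\^{\i}nz\u{a}nescu, V., Moraru, R.:
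{\em Twisted Fourier--Mukai transforms and bundles on non-K\"ahler elliptic surfaces.\/}
Math. Res. Lett. 13 (2006), 501--514.

\bibitem[Bu]{Bu} Buskin, N.:
{\em Every rational Hodge isometry between two $K3$ surfaces is algebraic.\/}
J. Reine Angew. Math. 755 (2019), 127--150.

\bibitem[Ca]{Ca} C\u{a}ld\u{a}raru, A.:
{\em Derived categories of twisted sheaves on Calabi--Yau manifolds.\/}
Thesis, Cornell University, 2000.

\bibitem[DP]{DP} Donagi, R., Pantev, T.:
{\em Torus fibrations, gerbes, and duality.\/}
Mem. Amer. Math. Soc. 193 (2008), no. 901.

\bibitem[FMW]{FMW} Friedman, R., Morgan, J., Witten, E.:
{\em Vector bundles over elliptic fibrations.\/}
J. Algebraic Geom. 8 (1999), 279--401.

\bibitem[Gri]{Gri} Grivaux, J.:
{\em Chern classes in Deligne cohomology for coherent analytic sheaves.\/}
Math. Ann. 347 (2010), 249--284.

\bibitem[Gro]{Gro} Grothendieck, A.:
{\em Le groupe de Brauer II.\/}
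In: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 67--87.

\bibitem[Hu]{Hu} Huybrechts, D.:
{\em Lectures on $K3$ surfaces.\/}
Cambridge Studies in Advanced Mathematics 158, Cambridge University Press, 2016.

\bibitem[Ko]{Ko} Kodaira, K.:
{\em On compact analytic surfaces II, III.\/}
Ann. of Math. 77 (1963), 563--626, and 78 (1963), 1--40.

\bibitem[Ma1]{Ma1} Markman, E.:
{\em The Beauville--Bogomolov class as a characteristic class.\/}
J. Algebraic Geom. 29 (2020), 199--245.

\bibitem[Ma2]{Ma2} Markman, E.:
{\em Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type.\/}
In: Algebraic and complex geometry, Springer Proc. Math. Stat. 71 (2014), 241--283.

\bibitem[Ma3]{Ma3} Markman, E.:
{\em Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic.\/}
Compos. Math. 160 (2024), 1261--1303.

\bibitem[MM]{MM} Markman, E., Mehrotra, S.:
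{\em A global Torelli theorem for rigid hyperholomorphic sheaves.\/}
arXiv preprint, October 2013.

\bibitem[MMV]{MMV} Markman, E., Mehrotra, S., Verbitsky, M.:
{\em Rigid hyperholomorphic sheaves remain rigid along twistor deformations of the underlying hyperk\"ahler manifold.\/}
Eur. J. Math. 5 (2019), 964--1012.

\bibitem[Mu]{Mu} Mukai, S.:
{\em Duality between $D(X)$ and $D(\hat{X})$ with its application to Picard sheaves.\/}
Nagoya Math. J. 81 (1981), 153--175.

\bibitem[Ve]{Ve} Verbitsky, M.:
{\em Degenerate twistor spaces for hyperk\"ahler manifolds.\/}
J. Geom. Phys. 91 (2015), 2--11.

\bibitem[Vo1]{Vo1} Voisin, C.:
{\em A counterexample to the Hodge conjecture extended to K\"ahler varieties.\/}
Int. Math. Res. Not. 2002, no. 20, 1057--1075.

\bibitem[Vo2]{Vo2} Voisin, C.:
{\em Intrinsic pseudo-volume forms and $K$-correspondences.\/}
In: The Fano Conference, Univ. Torino, 2004, 761--792.

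\bibitem[Zu]{Zu} Zucker, S.:
{\em The Hodge conjecture for cubic fourfolds.\/}
Compositio Math. 34 (1977), 199--209.

\end{thebibliography}
\end{document}
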